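\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{procedure}{Procedure}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Split-Sample Ridge Canonical Correlation Analysis and the Exact Detection Limit under Unknown Covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Many studies record two large sets of measurements on the same subjects, and must first decide whether the two sets are related at all. Canonical correlation analysis (CCA) is the classical tool for this purpose, but it degenerates when the variables outnumber the subjects. Its information-theoretic limits have been identified when the covariance matrix of each set is either known or completely unrestricted. Here we treat the usual intermediate assumption, that these matrices are unknown and have bounded condition numbers. For Gaussian data whose dimensions are arbitrary fixed multiples of the sample size, we determine the limiting minimax power of tests of independence at every signal strength. It reaches one at an explicit critical correlation. For a single canonical pair, the same value is the threshold for estimating directions that remain correlated on new subjects. Both limits are attained by a ridge form of CCA in which every covariance factor is computed from its own subsample. The optimal ridge parameter is given in closed form.
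\end{abstract}

\section{Introduction}

\IEEEPARstart{C}{anonical} correlation analysis, or CCA \cite{Hotelling}, looks for the most strongly correlated linear combinations of two groups of variables. With $n$ subjects and groups of sizes $p$ and $q$, the largest sample canonical correlation equals one whenever $p+q>n$, whatever the population may be. The common remedies are a sparsity constraint (e.g., \cite{Witten,Gossmann}) and a ridge penalty \cite{Vinod}. When sparsity cannot be assumed, the basic question is how strong a canonical correlation $\rho$ must be before any method can find it.

However, sharp answers are available only at two extremes. Let $p/n\to\gamma_X$ and $q/n\to\gamma_Y$. If the covariance matrix of each group is known, the threshold is $\rho^4=\gamma_X\gamma_Y$ (see \cite{Du}, and \cite{Li} for related spiked models). If these matrices are unrestricted, invariance leads to the sample canonical correlations. For $\gamma_X+\gamma_Y<1$ the largest of them separates from the others when $\rho^4>\gamma_X\gamma_Y/\{(1-\gamma_X)(1-\gamma_Y)\}$ \cite{Bao}. The power envelope of invariant tests below this value is found in \cite{JO}, and the accuracy of the sample canonical variates in \cite{BG}. For unknown but well-conditioned matrices there are calibrated tests (e.g., \cite{SR,YangPan}) and lower bounds on the order of magnitude of a detectable signal \cite{Ramdas}. In the proportional regime that order is a constant, so such bounds do not locate the threshold. To our knowledge, the threshold, the best attainable power and the optimal amount of regularization have all remained undetermined.

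In this work we determine all three, for all $\gamma_X,\gamma_Y\in(0,\infty)$ and all bounds on the condition numbers. The two extremes above are special cases of the resulting formula. We also show that the threshold for testing is the threshold for estimation, and that a test can reach it without knowing the condition numbers.

Our starting point is the sample splitting scheme of Gossmann, Zille, Calhoun and Wang \cite{Gossmann}. They obtain a direction $\bv$, a covariance estimate and the score $X^TY\bv$ from three disjoint subsamples, and choose the first step so that the last one is low-dimensional. We use both parts of this idea. For testing, we apply the score map repeatedly, give every factor its own subsample, and average over all splits. For estimation, we let one subsample reduce the dimension until the other can finish the job.

Several other ingredients are borrowed. Unbiased estimation of matrix polynomials as a substitute for an unknown inverse covariance is used in \cite{Robins,KV}; see \cite{CLM,Lu} for recent work on regression with unknown design covariance. Our statistics reduce to weighted counts of cycles and paths, as in \cite{BM,HS,Li}. The lower bounds use second moments \cite{Perry,Banks} and the conditioning argument of \cite{Janson,BM}. What is new is the least favorable covariance, the ridge statistic that matches it uniformly over the model, and the two-stage estimator.

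\section{Canonical Correlation Analysis}

\subsection{Data structure and notation}

We observe independent vectors $\bz_i=(\bx_i,\by_i)\in\R^p\times\R^q$, $i=1,\dots,n$, with law $\mathcal N(0,\Gamma)$, where
\[
\Gamma=\begin{bmatrix}\Sigma_X&\Sigma_{XY}\\ \Sigma_{YX}&\Sigma_Y\end{bmatrix}.
\]
Put $d=p+q$, and let $\Pi_X,\Pi_Y$ be the coordinate projections of $\R^d$ onto the two blocks. All limits are taken as $n\to\infty$ with $p/n\to\gamma_X\in(0,\infty)$ and $q/n\to\gamma_Y\in(0,\infty)$. The letter $e$ stands for either $X$ or $Y$. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $(n)_j=n(n-1)\cdots(n-j+1)$. The standard normal distribution function is $\Phi$, and $z_\alpha=\Phi^{-1}(1-\alpha)$.

\subsection{Classical CCA}

The population canonical correlations $\rho_1\ge\rho_2\ge\cdots$ are the singular values of $\Sigma_X^{-1/2}\Sigma_{XY}\Sigma_Y^{-1/2}$. Classical CCA replaces $\Gamma$ in this matrix by the sample covariance.

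\subsection{Ridge CCA}

Ridge CCA replaces $\Sigma_e^{-1}$ by
\begin{equation}\label{eq:ridge}
\{(1-\theta_e)I+\theta_e\Sigma_e\}^{-1}=\sum_{k\ge0}\theta_e^k(I-\Sigma_e)^k,\qquad 0\le\theta_e\le1.
\end{equation}
The series converges when $0\prec\Sigma_e\preceq I$. The value $\theta_e=1$ gives classical CCA, and $\theta_e=0$ gives partial least squares.

\section{Defining the detection limit for CCA}

Fix $\kappa_X,\kappa_Y\in[1,\infty)$, and consider all $\Gamma$ with
\begin{equation}\label{eq:class}
\kappa_X^{-1}I\preceq\Sigma_X\preceq I,\qquad \kappa_Y^{-1}I\preceq\Sigma_Y\preceq I.
\end{equation}
Among these, let $\mathcal H_0$ consist of those with $\Sigma_{XY}=0$, and $\mathcal H_1(\rho)$ of those with $\rho_1\ge\rho$. The rank of $\Sigma_{XY}$ is not restricted.

\begin{definition}[Minimax power]
For $\alpha,\rho\in(0,1)$, let
\[
\beta_n(\rho)=\sup\Big\{\inf_{\mathcal H_1(\rho)}\E\psi:\ \psi\text{ is a test with }\sup_{\mathcal H_0}\E\psi\le\alpha\Big\}.
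\]
\end{definition}

Each block enters the answer through the constants
\begin{equation}\label{eq:const}
a_e=\min\{\gamma_e,1-\kappa_e^{-1}\},\qquad \theta_e=\frac{a_e}{\gamma_e},\qquad \Lambda_e=\frac{\gamma_e-a_e^2}{(1-a_e)^2}.
\end{equation}
Note that $a_e<1$, $a_e^2<\gamma_e$ and $\theta_e\le1$. Explicitly,
\[
\Lambda_e=\begin{cases}\kappa_e^2\gamma_e-(\kappa_e-1)^2,&\text{if }\kappa_e(1-\gamma_e)\le1,\\ \gamma_e/(1-\gamma_e),&\text{otherwise.}\end{cases}
\]
Define the critical correlation $\rho_c=(\Lambda_X\Lambda_Y)^{1/4}$.

\begin{theorem}[Detection limit]\label{thm:main}
For all $\alpha,\rho\in(0,1)$,
\[
\lim_{n\to\infty}\beta_n(\rho)=\begin{cases}\Phi(\sigma-z_\alpha),&\rho<\rho_c,\\ 1,&\rho\ge\rho_c,\end{cases}
\qquad\text{where }\sigma^2=-\tfrac12\log\Big(1-\frac{\rho^4}{\rho_c^4}\Big).
\]
\end{theorem}

The theorem is deduced in Section~\ref{sec:opt} from the analysis of the following procedure and a matching bound.

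\section{Split-sample ridge CCA}

Call $\tr(E_1\Gamma\cdots E_k\Gamma)$, with each $E_l\in\{\Pi_X,\Pi_Y\}$, a \emph{word}. Estimating its $k$ copies of $\Gamma$ from $k$ disjoint subsamples gives an unbiased estimate. The average of this estimate over all splits is
\begin{equation}\label{eq:split}
\frac1{(n)_k}\sum_{i_1,\dots,i_k\text{ distinct}}\tr\big(E_1\bz_{i_1}\bz_{i_1}^T\cdots E_k\bz_{i_k}\bz_{i_k}^T\big).
\end{equation}
We call \eqref{eq:split} the \emph{split estimator}. It extends by linearity to combinations of words and constants, and in the same way to matrix products without the trace.

For real polynomials $f$ and $g$, let $T_m$ be the split estimator of
\[
\varphi_m(\Gamma)=\tr\big[\{f(I-\Sigma_X)\,\Sigma_{XY}\,g(I-\Sigma_Y)\,\Sigma_{YX}\}^m\big].
\]

\subsection{Asymptotic distribution}

Write $f(t)=\sum_kf_kt^k$, and let $\lambda_1,\dots,\lambda_p$ be the eigenvalues of $\Sigma_X$. Define
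\begin{align}
w_f(k_0,\dots,k_j)&=(-1)^j\sum_{r_0,\dots,r_j\ge0}f_{j+r_0+\dots+r_j}\prod_{l=0}^j\lambda_{k_l}(1-\lambda_{k_l})^{r_l},\label{eq:w}\\
v_f&=\sum_{j\ge0}n^{-(j+1)}\sum_{k_0,\dots,k_j=1}^pw_f(k_0,\dots,k_j)^2.\label{eq:v}
\end{align}
All these sums are finite. Define $w_g$ and $v_g$ from $g$ and $\Sigma_Y$ in the same way. Expanding the square shows that $v_f$ is a fixed polynomial in the quantities $n^{-1}\tr\,\Sigma_X^k$. Substituting the split estimators of these traces gives an estimate $\hat v_f$, and likewise $\hat v_g$.

\begin{theorem}[Asymptotic normality]\label{thm:clt}
Fix nonzero polynomials $f,g$, real numbers $c_1,\dots,c_L$ that are not all zero, and $K\ge1$. Let the eigenvalues of $\Sigma_X$ and $\Sigma_Y$ lie in $[K^{-1},K]$. Put
\[
S=\sum_{m=1}^Lc_mT_m,\qquad \tau^2=\sum_{m=1}^L2m\,c_m^2(v_fv_g)^m,
\]
and define $\hat\tau^2$ as the positive part of the same expression in $\hat v_f,\hat v_g$. Then $\E S=\sum_mc_m\varphi_m(\Gamma)$ and $\Var\,S=O(1)$. Also $\tau$ is bounded away from $0$ and $\infty$, and $\hat\tau/\tau\to1$ in probability. If $\|\Sigma_{XY}\|_F=o(\sqrt n)$, then
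\[
(S-\E S)/\tau\overset{\mathcal D}{\longrightarrow}\mathcal N(0,1).
\]
\end{theorem}

\begin{proof}
See Appendix~\ref{app:clt}.
\end{proof}

\subsection{The testing procedure}

\begin{procedure}[Split-sample ridge test]\label{proc:test}
Choose integers $L,M\ge1$.
\begin{enumerate}
\item \emph{Ridge polynomials.} With $\theta_e$ from \eqref{eq:const}, truncate \eqref{eq:ridge} by setting $f(t)=\sum_{k=0}^M\theta_X^kt^k$ and $g(t)=\sum_{k=0}^M\theta_Y^kt^k$.
\item \emph{Splitting and averaging.} Compute $T_1,\dots,T_L$.
\item \emph{Combination.} Form $S=\sum_mc_mT_m$ with
\begin{equation}\label{eq:weights}
c_m=\frac1{2m}\Big\{\frac{\rho^2(1-a_X)(1-a_Y)}{\gamma_X\gamma_Y}\Big\}^m.
\end{equation}
\item \emph{Decision.} Compute $\hat\tau$, and reject independence if $S>z_\alpha\hat\tau$.
\end{enumerate}
\end{procedure}

For fixed $L$ and $M$ the procedure runs in polynomial time. Its analysis involves
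\[
b_e=\frac{\gamma_e(1-a_e)}{\gamma_e-a_e^2},\qquad \bar v_e=\frac{\gamma_e^2}{\gamma_e-a_e^2},\qquad \varepsilon=\max_e(1-\kappa_e^{-1})^{M+1}.
\]
These satisfy $\bar v_e/b_e^2=\Lambda_e$ and $b_e/\bar v_e=(1-a_e)/\gamma_e$.

\begin{theorem}[Size and power]\label{thm:power}
Run Procedure~\ref{proc:test} with any fixed weights $c_m\ge0$ that are not all zero. For each $K$, its rejection probability tends to $\alpha$ uniformly over all $\Gamma$ with $\Sigma_{XY}=0$ and eigenvalues in $[K^{-1},K]$. Uniformly over $\mathcal H_1(\rho)$, its power is at least $\Phi(\sigma_*-z_\alpha)-o(1)$, where
\begin{equation}\label{eq:drift}
\sigma_*=\frac{\sum_mc_m\{(1-\varepsilon)^2\rho^2b_Xb_Y\}^m}{\{\sum_m2m\,c_m^2(\bar v_X\bar v_Y)^m\}^{1/2}}.
\end{equation}
\end{theorem}

\begin{proof}
See Appendix~\ref{app:power}.
\end{proof}

\subsection{The estimation procedure}

\begin{procedure}[Two-stage ridge CCA]\label{proc:est}
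Choose $\delta,\eta\in(0,1)$ and integers $m,M\ge1$.
\begin{enumerate}
\item \emph{Two subsamples.} Set aside $\lfloor\delta n\rfloor$ observations. Take $f,g$ as in Procedure~\ref{proc:test}, with $\gamma_e$ replaced by $\gamma_e/(1-\delta)$.
\item \emph{Screening.} From the other observations compute the split estimator $\widehat\Psi$ of
\[
\Psi=\Sigma_{XY}N^m,\qquad N=g(I-\Sigma_Y)\,\Sigma_{YX}\,f(I-\Sigma_X)\,\Sigma_{XY}.
\]
Let $P_X$ and $P_Y$ project onto its leading $\lceil\eta n\rceil$ left and right singular vectors.
\item \emph{Low-dimensional fit.} Let $\widehat\Sigma_{XY}$ be the average of $\bx_i\by_i^T$ over the observations set aside. Return the leading singular vectors $\hat\bu,\hat\bv$ of $P_X\widehat\Sigma_{XY}P_Y$.
\end{enumerate}
\end{procedure}

\section{Optimality}\label{sec:opt}

The least favorable covariances differ from the identity in one direction per block. That direction has reduced variance and carries all of the cross-correlation. Precisely, let $\bu\in\R^p$ and $\bv\in\R^q$ be independent uniform unit vectors, and put
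\begin{equation}\label{eq:prior}
\Sigma_X=I-a_X\bu\bu^T,\qquad \Sigma_Y=I-a_Y\bv\bv^T,\qquad \Sigma_{XY}=r\,\bu\bv^T.
\end{equation}
For $r=0$ this lies in $\mathcal H_0$. For $r=\rho\sqrt{(1-a_X)(1-a_Y)}$ it lies in $\mathcal H_1(\rho)$. Denote the resulting mixture laws of the data by $P_0$ and $P_1$.

\begin{theorem}[Bound on the power]\label{thm:lower}
If $\rho<\rho_c$, then any tests $\psi_n$ with $\E_{P_0}\psi_n\le\alpha$ satisfy $\limsup\E_{P_1}\psi_n\le\Phi(\sigma-z_\alpha)$.
\end{theorem}

\begin{proof}
See Appendix~\ref{app:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:lower} bounds $\limsup\beta_n$. For the other direction, insert the weights \eqref{eq:weights} into \eqref{eq:drift}. This gives
\[
\sigma_*\ge(1-\varepsilon)^{2L}\Big\{\sum_{m=1}^L\frac{(\rho/\rho_c)^{4m}}{2m}\Big\}^{1/2}.
\]
At a nominal level $\alpha'<\alpha$, Procedure~\ref{proc:test} has size at most $\alpha$ for large $n$. Hence $\liminf\beta_n\ge\Phi(\sigma_*-z_{\alpha'})$. Let $\alpha'\uparrow\alpha$, then $M\to\infty$, then $L\to\infty$. The series sums to $\sigma^2$ if $\rho<\rho_c$, and diverges otherwise.
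\end{proof}

Above the threshold, neither the scale of the data nor the values of $\kappa_X$, $\kappa_Y$ and $\rho$ need to be known.

\begin{corollary}[Adaptation]\label{cor:adapt}
There are tests, depending only on $\alpha,\gamma_X,\gamma_Y$, such that the following holds for every $K$ when the eigenvalues of $\Sigma_X$ and $\Sigma_Y$ lie in $[K^{-1},K]$. The size is at most $\alpha$ for large $n$. The power tends to one whenever the condition numbers are at most $\kappa_X,\kappa_Y$ and $\rho_1\ge\rho$ for a fixed $\rho>\rho_c$.
\end{corollary}

\begin{proof}
See Appendix~\ref{app:power}.
\end{proof}

For estimated unit vectors $\hat\bu,\hat\bv$, let $R$ be the correlation of $\hat\bu^T\bx$ and $\hat\bv^T\by$ on a new subject, conditional on the data. Let $\mathcal H_1'(\rho)$ be the part of $\mathcal H_1(\rho)$ in which $\Sigma_{XY}$ has rank one.

\begin{theorem}[Estimation threshold]\label{thm:est}
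If $\rho<\rho_c$, every estimator has $\inf_{\mathcal H_1'(\rho)}\E R^2\to0$. If $\rho>\rho_c$, there are fixed $\delta,\eta,m,M$ for which Procedure~\ref{proc:est} has $\liminf_n\inf_{\mathcal H_1'(\rho)}\E R^2>0$.
\end{theorem}

\begin{proof}
See Appendix~\ref{app:est}.
\end{proof}

\section{Application to study design}

Table~\ref{tab} evaluates $\rho_c$ for two designs. All numbers in this section come from the limiting formulas, not from simulation.

\begin{table}[ht]
\centering
\begin{tabular}{ccccc}
\hline
$\gamma_X$&$\gamma_Y$&$\kappa_X$&$\kappa_Y$&$\rho_c$\\
\hline
0.25&0.25&1&1&0.500\\
0.25&0.25&1.2&1.2&0.566\\
0.25&0.25&$\ge4/3$&$\ge4/3$&0.577\\
2&0.05&1&$\ge20/19$&0.570\\
2&0.05&2&$\ge20/19$&0.779\\
2&0.05&4&$\ge20/19$&1.049\\
\hline
\end{tabular}
\caption{Critical correlations. A value above one means that no test is uniformly consistent.}
\label{tab}
\end{table}

The first design shows a transition in $\kappa_e$. Once $\kappa_e\ge1/(1-\gamma_e)$ in both blocks, we have $\theta_e=1$, and $\rho_c$ equals the threshold of classical CCA \cite{Bao}. From that point on, a bound on the condition numbers does not improve the worst-case threshold.

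In the second design classical CCA is degenerate, yet consistent testing and nontrivial estimation are possible for moderate $\kappa_X$. By contrast, take $f=g=1$ and $L=1$, which gives the usual unbiased estimate of $\|\Sigma_{XY}\|_F^2$. Theorem~\ref{thm:clt} shows that the power of this test against rank-one alternatives stays bounded away from one for every $\rho$.

The imaging genomics study in \cite{Gossmann} has $n=811$, $p=60372$ and $q=4950$. Since $\Lambda_e\ge\gamma_e$, these ratios give $\rho_c^4>454$. At level $0.05$ the limiting minimax power is then below $0.054$ for every $\rho<1$. A study of this shape has to rely on further structure, such as sparsity or strong latent factors.

\section{Discussion}

We have found the minimax power for testing the independence of two high-dimensional Gaussian vectors with unknown, well-conditioned covariances, and the threshold for estimating a canonical pair. The two blocks contribute separate factors to $\rho_c^4$. The ridge parameter that attains the limit is $\theta_e=\min\{1,(1-\kappa_e^{-1})/\gamma_e\}$.

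Some questions remain. Theorem~\ref{thm:est} assumes rank one, and it gives neither the best value of $\E R^2$ nor the behavior at $\rho=\rho_c$. Corollary~\ref{cor:adapt} adapts to the threshold, but not to the exact power below it. Our procedures run in polynomial time, but the degree grows as one approaches the limits, so faster versions would be valuable. Finally, the impossibility results hold in every model that contains the Gaussian one, whereas the positive results are proved only for Gaussian data.

\appendices

\section{Asymptotic normality proof}\label{app:clt}

Write $\bz_i=\Gamma^{1/2}\zeta_i$ with independent $\zeta_i\sim\mathcal N(0,I_d)$, and put $\Xi_i=\zeta_i\zeta_i^T-I$. Let $\Theta$ be a $j$-linear map from $d\times d$ matrices to a Euclidean space, and let $\|\Theta\|$ be the Euclidean norm of its array of coefficients. Define
\[
\langle\Theta\rangle=\frac1{(n)_j}\sum_{i_1,\dots,i_j\text{ distinct}}\Theta(\Xi_{i_1},\dots,\Xi_{i_j}).
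\]
Such averages are orthogonal for different $j$. We need three lemmas.

\begin{lemma}\label{lem:var}
$\E\|\langle\Theta\rangle\|^2\le2^j\,j!\,\|\Theta\|^2/(n)_j$.
\end{lemma}

\begin{proof}
Terms with different index sets are orthogonal. By Cauchy--Schwarz, each of the other $j!\,(n)_j$ pairs of terms contributes at most $\E\|\Theta(\Xi_1,\dots,\Xi_j)\|^2$. The covariance of the entries $(k,l)$ and $(k',l')$ of $\Xi_1$ is $\delta_{kk'}\delta_{ll'}+\delta_{kl'}\delta_{lk'}$. Hence $\E\{\tr(B\Xi_1)\}^2\le2\|B\|_F^2$ for every $B$. Applying this to one argument at a time gives $\E\|\Theta(\Xi_1,\dots,\Xi_j)\|^2\le2^j\|\Theta\|^2$.
\end{proof}

\begin{lemma}\label{lem:cycle}
Fix $J$. For $j\le J$ let $C_j:\{1,\dots,d\}^j\to\R$ be bounded uniformly in $n$, and let $\bar C_j$ be its average over the $2j$ rotations and reflections of its arguments. Put
\[
H=\sum_{j\le J}\frac1{(n)_j}\sum_{i_1,\dots,i_j\text{ distinct}}\ \sum_{\bk}C_j(\bk)\prod_{l=1}^j(\Xi_{i_l})_{k_lk_{l+1}},\qquad k_{j+1}=k_1.
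\]
If $\sum_j2j\,n^{-j}\sum_{\bk}\bar C_j(\bk)^2\to V$, then $H$ converges in distribution to $\mathcal N(0,V)$.
\end{lemma}

\begin{proof}
Replacing $C_j$ by $\bar C_j$ does not change $H$. Only $O(n^{j-1})$ tuples $\bk$ have a repeated entry, so by Lemma~\ref{lem:var} they may be dropped.

Consider the complete bipartite graph between subjects $i$ and variables $k$, and attach $\zeta_{ik}$ to the edge $(i,k)$. For $j\ge2$, each remaining product is the product $W_{\mathcal C}$ of these entries along a cycle $\mathcal C$ with $2j$ vertices. Each such cycle occurs $2j$ times. For $j=1$ the product is $W_{\mathcal C}=\zeta_{ik}^2-1$, which has variance $2$. We regard this as a cycle with one edge and two vertices. What is left of $H$ is therefore $\sum_{\mathcal C}\omega_{\mathcal C}W_{\mathcal C}$, where
\[
\omega_{\mathcal C}=O(n^{-|\mathcal C|/2}),\qquad \sum_{\mathcal C}\omega_{\mathcal C}^2\,\E W_{\mathcal C}^2\to V,
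\]
and $|\mathcal C|$ is the number of vertices.

The expectation of $W_{\mathcal C_1}\cdots W_{\mathcal C_s}$ is bounded for fixed $s$. It vanishes unless every edge that occurs belongs to at least two of the cycles. In that case so does every vertex, and the union has at most $\frac12\sum_t|\mathcal C_t|$ vertices. Configurations with fewer vertices contribute $O(1/n)$ to the $s$th moment.

If equality holds, every vertex lies in exactly two cycles. Suppose that $\mathcal C_t$ and $\mathcal C_{t'}$ share a vertex. Each edge of either cycle at that vertex must then belong to the other. Continuing along the cycles gives $\mathcal C_t=\mathcal C_{t'}$. Thus the cycles form vertex-disjoint identical pairs. Removing the disjointness constraint changes the sum by $O(1/n)$. The $s$th moment therefore tends to $(s-1)!!\,V^{s/2}$ for even $s$, and to zero for odd $s$.
\end{proof}

\begin{lemma}\label{lem:perturb}
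Let $\varphi$ be a fixed linear combination of words, plus a constant, and let $\hat\varphi$ be its split estimator. Let $\|\Gamma\|\le2K$, and let $\Gamma_0$ be diagonal with entries in $[K^{-1},K]$. Expand each word to obtain
\begin{equation}\label{eq:expand}
\varphi(\Gamma_0+\Gamma_0^{1/2}\Xi\Gamma_0^{1/2})=\varphi(\Gamma_0)+\sum_{j\ge1}\sum_{\bk}C_j(\bk)\,\Xi_{k_1k_2}\cdots\Xi_{k_jk_1}.
\end{equation}
Then the $C_j$ are bounded and $\Var\,\hat\varphi=O(1)$. With $H$ as in Lemma~\ref{lem:cycle},
\[
\E\{\hat\varphi-\varphi(\Gamma)-H\}^2=O(\|\Gamma-\Gamma_0\|_F^2/n).
\]
\end{lemma}

\begin{proof}
Substitute $\bz_i\bz_i^T=\Gamma+\Gamma^{1/2}\Xi_i\Gamma^{1/2}$ in \eqref{eq:split}. Then $\hat\varphi-\varphi(\Gamma)$ is a fixed linear combination of averages $\langle\Theta\rangle$ with
\[
\Theta(\Xi_1,\dots,\Xi_j)=\tr(B_1\Xi_1\cdots B_j\Xi_j),\qquad \|\Theta\|=\prod_l\|B_l\|_F.
\]
Each \emph{gap} $B_l$ is a product of projections and copies of $\Gamma^{1/2}$. Hence $\|B_l\|=O(1)$ and $\|B_l\|_F=O(\sqrt n)$, and Lemma~\ref{lem:var} bounds the variance.

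Let $B_l^0$ be the same product with $\Gamma_0$ in place of $\Gamma$. The difference $D=\Gamma^{1/2}-\Gamma_0^{1/2}$ solves $\Gamma^{1/2}D+D\Gamma_0^{1/2}=\Gamma-\Gamma_0$. In the eigenbases of the two roots this gives $\|D\|_F\le\sqrt K\|\Gamma-\Gamma_0\|_F$. Consequently
\begin{equation}\label{eq:gap}
\|B_l-B_l^0\|_F=O(\|\Gamma-\Gamma_0\|_F).
\end{equation}
Replace the gaps one at a time, and apply Lemma~\ref{lem:var} to each difference. The $B_l^0$ are diagonal and bounded, so the result of all replacements is $H$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:clt}}

The statistics are invariant under separate rotations of $\bx$ and $\by$. We may thus assume that $\Gamma_0=\diag(\Sigma_X,\Sigma_Y)$ is diagonal. Unbiasedness follows from \eqref{eq:split}, and the variance bound from Lemma~\ref{lem:perturb}. That lemma also shows that $n^{-1}\tr\,\Sigma_e^k$ is estimated with error $O_P(1/n)$. The term $j=\deg f$ in \eqref{eq:v} equals $f_j^2(n^{-1}\tr\,\Sigma_X^2)^{j+1}$. Hence $v_f$, and likewise $v_g$, is bounded away from zero as well as from infinity. This proves the claims about $\tau$ and $\hat\tau$.

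For the limit law, pass to a subsequence on which $\tau$ converges. By Lemmas~\ref{lem:cycle} and~\ref{lem:perturb}, it remains to evaluate the variance in Lemma~\ref{lem:cycle}. In the expansion \eqref{eq:expand} of $\varphi_m$, the factor $\Sigma_{XY}$ becomes $\Sigma_X^{1/2}\Xi_{XY}\Sigma_Y^{1/2}$. Between two cross factors stands
\[
\Sigma_X^{1/2}f\big(I-\Sigma_X-\Sigma_X^{1/2}\Xi_{XX}\Sigma_X^{1/2}\big)\Sigma_X^{1/2},
\]
or its analogue for $Y$. Multiplying out the powers shows that the entries of this matrix are sums of terms $w_f(k_0,\dots,k_j)\,\Xi_{k_0k_1}\cdots\Xi_{k_{j-1}k_j}$, with $w_f$ as in \eqref{eq:w}.

Call $\bk$ \emph{standard} if it consists of $2m$ runs that lie alternately in the $X$ block and the $Y$ block, starting with $X$. Then $C_j$ is supported on standard tuples. There it equals $w(\bk)$, the product of $w_f$ or $w_g$ over the runs. Extend $w$ to all tuples with $2m$ runs in cyclic order. It is invariant under rotations and reflections.

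Exactly $2m$ of the $2j$ symmetries make such a tuple standard. Therefore $\bar C_j=(m/j)w$, and the sum of $w^2$ over all these tuples is $j/m$ times its sum over the standard ones. It follows that
\[
\sum_j2j\,n^{-j}\sum_{\bk}\bar C_j(\bk)^2=2m\sum_jn^{-j}\sum_{\bk\text{ standard}}w(\bk)^2=2m(v_fv_g)^m.
\]
Different values of $m$ give disjoint supports, so the variance for $S$ is $\tau^2$. \hfill$\square$

\section{Size and power proofs}\label{app:power}

\subsection{Proof of Theorem~\ref{thm:power}}

Theorem~\ref{thm:clt} holds along every sequence of parameters, which gives the claim about the size. Now assume \eqref{eq:class}.

\emph{Variance.} For $0<\lambda\le1$ we have $\sum_{r\ge0}\lambda(1-\lambda)^r=1$. Also $0\le f_{j+r}\le\theta_X^j$ for all $r\ge0$. Thus $|w_f(k_0,\dots,k_j)|\le\theta_X^j$, and
\begin{equation}\label{eq:vbound}
v_f\le\sum_{j=0}^M(p/n)^{j+1}\theta_X^{2j}\le\frac{\gamma_X}{1-\gamma_X\theta_X^2}+o(1)=\bar v_X+o(1).
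\end{equation}
The same argument gives $v_g\le\bar v_Y+o(1)$.

\emph{Mean.} For $0\le t\le1-\kappa_X^{-1}$,
\[
(1-t)f(t)=\frac{1-t}{1-\theta_Xt}\{1-(\theta_Xt)^{M+1}\}\ge(1-\varepsilon)b_X.
\]
Indeed, if $\theta_X=1$, the fraction equals $1=b_X$. Otherwise $a_X=1-\kappa_X^{-1}$, and the fraction decreases to $b_X$ at $t=a_X$. Hence $F=\Sigma_X^{1/2}f(I-\Sigma_X)\Sigma_X^{1/2}\succeq(1-\varepsilon)b_XI$. The corresponding matrix $G$ for $Y$ satisfies $G\succeq(1-\varepsilon)b_YI$. Now $\varphi_m$ is the sum of the $2m$th powers of the singular values of $F^{1/2}\Sigma_X^{-1/2}\Sigma_{XY}\Sigma_Y^{-1/2}G^{1/2}$. Therefore
\begin{equation}\label{eq:mbound}
\varphi_m(\Gamma)\ge\{(1-\varepsilon)^2b_Xb_Y\}^m\sum_i\rho_i^{2m}.
\end{equation}

Take any sequence in $\mathcal H_1(\rho)$. After passing to a subsequence, $\|\Sigma_{XY}\|_F^2/n$ either tends to zero or is bounded away from zero. In the first case \eqref{eq:vbound} and \eqref{eq:mbound} give $\E S/\tau\ge\sigma_*-o(1)$, and Theorem~\ref{thm:clt} gives the claim. In the second case $\sum_i\rho_i^2\ge\|\Sigma_{XY}\|_F^2$ is of order $n$. By Jensen's inequality so is $\sum_i\rho_i^{2m}$. Then $\E S\to\infty$ while $\Var\,S=O(1)$ and $\hat\tau=O_P(1)$, and the power tends to one. \hfill$\square$

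\subsection{Proof of Corollary~\ref{cor:adapt}}

Enumerate by $i\ge1$ all choices of $M$, of rational bounds $\kappa_X',\kappa_Y'\ge1$, and of positive rational factors by which to rescale $\bx$ and $\by$. Let $\psi_{i,m}$ be Procedure~\ref{proc:test} for choice $i$, using $T_m$ alone, at level $\alpha2^{-i-m}$.

For each integer $J$, Theorem~\ref{thm:power} provides $n_J$ such that $\max_{i,m\le J}\psi_{i,m}$ has size at most $\alpha$ when $n\ge n_J$ and the eigenvalues lie in $[J^{-1},J]$. Take $n_J$ strictly increasing, and use this test for $n_J\le n<n_{J+1}$.

Given a sequence of alternatives, pass to a subsequence on which $\|\Sigma_X\|$ and $\|\Sigma_Y\|$ converge. The critical correlation is continuous in $\kappa_X,\kappa_Y$. Hence there is a choice $i$ for which the rescaled data eventually satisfy \eqref{eq:class} with bounds $\kappa_e'$, and for which the critical value $\rho_c'$ satisfies $(1-\varepsilon)\rho>\rho_c'$. For $\psi_{i,m}$, formula \eqref{eq:drift} reads
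\[
\sigma_*=\{(1-\varepsilon)\rho/\rho_c'\}^{2m}/\sqrt{2m}.
\]
This grows exponentially in $m$, whereas $z_{\alpha2^{-i-m}}=O(\sqrt m)$. Since $m$ is arbitrary, the power tends to one. \hfill$\square$

\section{Lower bound proof}\label{app:lower}

Let $Q$ be the law of the data when $\Gamma=I$. The covariance \eqref{eq:prior} equals $I+W\Delta W^T$, where $W$ has columns $(\bu,0)$ and $(0,\bv)$, and
\[
\Delta=\begin{bmatrix}-a_X&r\\ r&-a_Y\end{bmatrix}.
\]
Both $I+\Delta$ and $I-\Delta$ are positive definite, so $\|\Delta\|<1$. Define the $2\times2$ matrix $A$ by $A_{ee'}=\Delta_{ee'}^2/\sqrt{\gamma_e\gamma_{e'}}$. Subscripts $0$ and $1$ will indicate the two values of $r$. A direct calculation gives
\begin{equation}\label{eq:detA}
\det(I-A_1)=(1-\rho^4/\rho_c^4)\det(I-A_0).
\end{equation}
For $\rho<\rho_c$, both matrices $I-A_i$ are thus positive definite. As $A_i$ is symmetric with nonnegative entries, $\|A_i\|<1$. Put $V_i=-\frac12\log\det(I-A_i)$. By \eqref{eq:detA}, $V_1-V_0=\sigma^2$.

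\begin{lemma}\label{lem:trace}
Let $\Delta$ be a symmetric $2\times2$ matrix with $\|\Delta\|\le1$, and let $D$ be diagonal with positive entries. Then $\tr\{(\Delta D)^{2k}\}\le\tr(\Delta D^k\Delta D^k)$ for all integers $k\ge1$.
\end{lemma}

\begin{proof}
Let $x_1\ge x_2$ be the $2k$th powers of the eigenvalues of $D^{1/2}\Delta D^{1/2}$. Let $y_1\ge y_2$ be the squares of those of $D^{k/2}\Delta D^{k/2}$. Apply the three lines theorem to $z\mapsto D^{kz/2}\Delta D^{kz/2}$ on $0\le\mathrm{Re}\,z\le1$, at $z=1/k$. This gives $x_1\le y_1$. Since $|\det\Delta|\le1$, we also have $x_1x_2\le y_1y_2$. The case $x_1=0$ is trivial. Otherwise $y\mapsto y+x_1x_2/y$ is increasing for $y\ge x_1$, so $y_1+y_2\ge y_1+x_1x_2/y_1\ge x_1+x_2$.
\end{proof}

\begin{lemma}\label{lem:second}
Let $\rho<\rho_c$ and $i\in\{0,1\}$. Let $\cL_{\bu,\bv}$ be the likelihood ratio of \eqref{eq:prior} with respect to $Q$, and let $\cL_i=\E_{\bu,\bv}\cL_{\bu,\bv}=dP_i/dQ$. Then
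\[
\E_Q\cL_i^2\to e^{V_i},\qquad \E_Q\big\|\E_{\bu,\bv}(\cL_{\bu,\bv}\,\bu\bu^T)\big\|_F^2=O(1/n).
\]
\end{lemma}

\begin{proof}
Let $(\bu',\bv')$ be an independent copy of $(\bu,\bv)$. Put $s=\bu^T\bu'$, $t=\bv^T\bv'$ and $D=\diag(s,t)$. A Gaussian integral gives $\E_Q(\cL_{\bu,\bv}\cL_{\bu',\bv'})=\Omega(s,t)^{-n/2}$, where
\[
\Omega(s,t)=\det\{I-(\Delta D)^2\}=1-(a_X^2s^2+a_Y^2t^2+2r^2st)+(\det\Delta)^2s^2t^2.
\]
The two quantities in the lemma are thus $\E\,\Omega^{-n/2}$ and $\E(s^2\Omega^{-n/2})$.

We have $\Omega(s,t)\ge\Omega(|s|,|t|)>0$. For $s,t\in(0,1)$, Lemma~\ref{lem:trace} yields
\begin{align*}
-\log\Omega(s,t)&=\sum_{k\ge1}\frac{\tr\{(\Delta D)^{2k}\}}k\le\sum_{k\ge1}\frac{a_X^2s^{2k}+a_Y^2t^{2k}+2r^2s^kt^k}k\\
&\le\|A\|\sum_{k\ge1}\frac{\gamma_Xs^{2k}+\gamma_Yt^{2k}}k=-\|A\|\{\gamma_X\log(1-s^2)+\gamma_Y\log(1-t^2)\}.
\end{align*}
The variables $s$ and $t$ are independent, with densities proportional to $(1-s^2)^{(p-3)/2}$ and $(1-t^2)^{(q-3)/2}$. Change variables to $\xi=(\sqrt p\,s,\sqrt q\,t)$. The density of $\xi$ has a bounded normalizing constant and converges to the standard normal density. Since $\|A\|<1$, its product with $\Omega^{-n/2}$ is at most $Ce^{-c\|\xi\|^2}$ for large $n$, with fixed $C,c>0$. Also $\Omega^{-n/2}\to\exp(\xi^TA\xi/2)$ pointwise. Dominated convergence gives $\E\,\Omega^{-n/2}\to\det(I-A)^{-1/2}$. The second claim follows from the same bound and $s^2=\xi_1^2/p$.
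\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Fix $J$. For $\Delta=\Delta_i$, let $S_i$ be the split estimator of
\[
\varphi(\Gamma)=\sum_{j=1}^J\frac1{2j}\sum_{e_1,\dots,e_j}\Big(\prod_{l=1}^j\frac{\Delta_{e_le_{l+1}}}{\gamma_{e_l}}\Big)\tr\{\Pi_{e_1}(\Gamma-I)\cdots\Pi_{e_j}(\Gamma-I)\},
\]
where $e_{j+1}=e_1$. Then $\varphi(I)=0$, and for all $\bu,\bv$,
\[
\varphi(I+W\Delta_iW^T)=V_i^J:=\sum_{j\le J}\frac{\tr A_i^j}{2j}.
\]
As $J\to\infty$, $V_i^J\uparrow V_i$.

Apply Lemmas~\ref{lem:cycle} and~\ref{lem:perturb} with $\Gamma_0=I$. The coefficient $C_j(\bk)$ is $(2j)^{-1}\prod_l\Delta_{e_le_{l+1}}/\gamma_{e_l}$, where $e_l$ is the block of $k_l$. It is already symmetric, and the limiting variance is $V_i^J$. Thus $S_i$ is asymptotically $\mathcal N(0,V_i^J)$ under $Q$. It is asymptotically $\mathcal N(V_i^J,V_i^J)$ under $P_i$, because $\|W\Delta_iW^T\|_F$ is bounded.

The coefficients of $S_0$ are supported on tuples within one block, and those of $S_1-S_0$ on tuples that meet both blocks. Applying the same lemmas to linear combinations shows that, under $Q$, the pair $(S_0,S_1)$ converges to $(G_0,G_1)$. Here $G_0\sim\mathcal N(0,V_0^J)$ and $G_1-G_0\sim\mathcal N(0,V_1^J-V_0^J)$ are independent.

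For $B>0$ let $h_i(x)=\min\{e^{x-V_i^J/2},B\}$, which is bounded and continuous. By Lemma~\ref{lem:second} and the two limit laws of $S_i$,
\begin{align*}
\E_Q\{\cL_i-h_i(S_i)\}^2&=\E_Q\cL_i^2-2\E_{P_i}h_i(S_i)+\E_Qh_i(S_i)^2\\
&\to e^{V_i}-e^{V_i^J}+\E\{e^{G_i-V_i^J/2}-h_i(G_i)\}^2.
\end{align*}
This limit tends to zero as $B\to\infty$ and then $J\to\infty$. For $c>0$ we may therefore replace $\cL_i$ by $h_i(S_i)$ in $\E_Q(\cL_1-c\cL_0)_+$, and take the limits in $n$, $B$ and $J$ in this order. The independent factor $e^{G_0-V_0^J/2}$ has mean one, so
\[
\E_Q(\cL_1-c\cL_0)_+\to\E(e^{\sigma Z-\sigma^2/2}-c)_+,\qquad Z\sim\mathcal N(0,1).
\]
For $c=e^{\sigma z_\alpha-\sigma^2/2}$ the right side equals $\Phi(\sigma-z_\alpha)-c\alpha$. Finally, $\E_{P_1}\psi_n\le c\alpha+\E_Q(\cL_1-c\cL_0)_+$. \hfill$\square$

\section{Estimation threshold proof}\label{app:est}

\subsection{Below the threshold}

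Under \eqref{eq:prior} we have $R^2\le(\hat\bu^T\bu)^2$. Averaging over the prior and using Lemma~\ref{lem:second},
\[
\E(\hat\bu^T\bu)^2=\E_Q\big\{\hat\bu^T\E_{\bu,\bv}(\cL_{\bu,\bv}\,\bu\bu^T)\hat\bu\big\}\le\E_Q\big\|\E_{\bu,\bv}(\cL_{\bu,\bv}\,\bu\bu^T)\big\|_F\to0.
\]
The prior is supported in $\mathcal H_1'(\rho)$, which proves the first claim.

\subsection{Above the threshold}

In this part $b_e$, $\bar v_e$, $v_f$ and $v_g$ refer to the screening subsample. Put $\nu=\sqrt{\bar v_X\bar v_Y}$. Since $\rho>\rho_c$, by continuity we can fix $\delta$ and $M$ such that
\[
\mu_0:=(1-\varepsilon)^2\rho^2b_Xb_Y>\nu.
\]
From now on, $C$ and $c$ denote positive constants that do not depend on $m$, $\eta$, $n$ or $\Gamma$. The terms $O(\cdot)$ and $o(\cdot)$ may depend on $m$, and are uniform over $\mathcal H_1'(\rho)$.

Write $\Sigma_{XY}=\omega\,\bh_X\bh_Y^T$ with unit vectors $\bh_X,\bh_Y$. Then $\rho/\sqrt{\kappa_X\kappa_Y}\le\omega\le1$. Let $\mu=\varphi_1(\Gamma)$, so that $\mu\ge\mu_0$ by \eqref{eq:mbound}. Since $N$ has rank one and trace $\mu$, and $I\preceq g(I-\Sigma_Y)\preceq(M+1)I$,
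\[
\Psi=\omega\mu^m\bh_X\bh_Y^T,\qquad \|N^l\|\le C\mu^l\quad(l\ge0).
\]
We claim that
\begin{align}
\Var(\bh_X^T\widehat\Psi\bh_Y)&=o(1),\label{eq:e1}\\
n^{-1}\E\|\widehat\Psi\|_F^2&\le C\nu^{2m}+o(1),\label{eq:e2}\\
\E\|\widehat\Psi\bh_Y\|^2+\E\|\widehat\Psi^T\bh_X\|^2&\le C\mu^{2m}+o(1).\label{eq:e3}
\end{align}

\emph{Expansion.} While proving these claims, let $n$ denote the size of the screening subsample. Take $\Gamma_0=\diag(\Sigma_X,\Sigma_Y)$ diagonal. As in Lemma~\ref{lem:perturb}, $\widehat\Psi-\Psi$ is a fixed linear combination of averages of products $B_0\Xi_{i_1}B_1\cdots\Xi_{i_j}B_j$. By \eqref{eq:gap}, $\|B_l-B_l^0\|_F=O(1)$. Multiplying by unit vectors on both sides gives $\|\Theta\|^2=O(n^{j-1})$. Lemma~\ref{lem:var} then proves \eqref{eq:e1}.

We also need a formula for paths. Let $C_j$ be a bounded array, $\bh$ a deterministic vector, and $\mathbf e_k$ the $k$th standard basis vector. Then
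\begin{equation}\label{eq:path}
\E\Big\|\frac1{(n)_j}\sum_{i_1,\dots,i_j\text{ distinct}}\ \sum_{k_1,\dots,k_{j+1}}C_j(k_1,\dots,k_j)\,h_{k_{j+1}}\mathbf e_{k_1}\prod_{l=1}^j(\Xi_{i_l})_{k_lk_{l+1}}\Big\|^2=\Big\{n^{-j}\sum_{\bk}C_j(\bk)^2+o(1)\Big\}\|\bh\|^2.
\end{equation}
To see this, drop the terms in which $k_1,\dots,k_{j+1}$ are not distinct. By Lemma~\ref{lem:var} their mean square is $O(\|\bh\|^2/n)$. The other products run along self-avoiding paths in the bipartite graph. Distinct paths from the same vertex $k_1$ have distinct edge sets, so these products are orthonormal.

\emph{Proof of \eqref{eq:e2}.} The term $\Psi$ has bounded Frobenius norm. In all other terms, replacing every gap by its diagonal version costs $O(1)$ in mean squared Frobenius norm, by Lemma~\ref{lem:var}. After this replacement every cross factor contains a $\Xi$. A path then starts with one $X$ variable of weight at most one. It continues through $m$ pairs of runs with weights $w_g$ and $w_f$, and ends at the column index, again with weight at most one. By \eqref{eq:path} and orthogonality across $j$, each column has mean squared norm at most $(p/n)(v_fv_g)^m+o(1)$. Now use \eqref{eq:vbound}.

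\emph{Proof of \eqref{eq:e3}.} Number the factors of $\Sigma_{XY}N^m$ by $l=0,\dots,m$. Group the terms of $(\widehat\Psi-\Psi)\bh_Y$ according to the last factor $l$ that contains a $\Xi$. That factor expands into at most $C$ products, each with at most $2M+2$ copies of $\Xi$. Fix one of them.

To the right of the last $\Xi$ stands a deterministic vector of norm at most $C\mu^{m-l}$. By Lemma~\ref{lem:var}, the gaps to its left may be replaced by their diagonal versions at a cost of $O(1/n)$ in mean square. For $l\ge1$, the factors before factor $l$ then supply one $X$ variable and $l-1$ pairs of runs. In \eqref{eq:path} these contribute at most $(p/n)(v_fv_g)^{l-1}$. The at most $2M+2$ remaining variables contribute at most $C$. For $l=0$ there is a single variable, which contributes at most $C$.

Thus group $l$ has $L^2$ norm at most $C\nu^l\mu^{m-l}+o(1)$. Since $\nu/\mu\le\nu/\mu_0<1$, the sum over $l$ is at most $C\mu^m+o(1)$. Also $\|\Psi\bh_Y\|\le\mu^m$. Exchanging $X$ and $Y$ gives the bound for $\widehat\Psi^T\bh_X$.

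\emph{Screening.} Let $n$ again denote the full sample size. By \eqref{eq:e1}--\eqref{eq:e3} and Markov's inequality, for large $n$ the following hold together with probability at least $1/2$:
\[
\bh_X^T\widehat\Psi\bh_Y\ge\tfrac34\omega\mu^m,\qquad \|\widehat\Psi\bh_Y\|+\|\widehat\Psi^T\bh_X\|\le C\mu^m,\qquad \|\widehat\Psi\|_F\le C\sqrt n\,\nu^m.
\]
We have $P_X\widehat\Psi=\widehat\Psi P_Y$. Every singular value beyond the first $\lceil\eta n\rceil$ is at most $C\nu^m/\sqrt\eta$. Given $\eta$, choose $m$ so large that this bound is at most $\omega\mu^m/4$ throughout $\mathcal H_1'(\rho)$. Then
\[
\tfrac12\omega\mu^m\le\bh_X^TP_X\widehat\Psi\bh_Y\le C\mu^m\min\{\|P_X\bh_X\|,\|P_Y\bh_Y\|\}.
\]
Hence $\|P_X\Sigma_{XY}P_Y\|=\omega\|P_X\bh_X\|\,\|P_Y\bh_Y\|\ge c$, where $c$ depends on neither $\eta$ nor $m$.

\emph{Low-dimensional fit.} The singular values of an $n'\times k$ standard Gaussian matrix with $k\le n'$ lie within $\sqrt k+t$ of $\sqrt{n'}$, with probability at least $1-2e^{-t^2/2}$ \cite[Theorem II.13]{DS}. Condition on the screening subsample. The vectors $(P_X\bx_i,P_Y\by_i)$ that were set aside are independent and Gaussian. They lie in a space of dimension $2\lceil\eta n\rceil$, and their covariance has norm at most $2$. For $\eta\le\delta/4$ it follows that
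\[
\|P_X(\widehat\Sigma_{XY}-\Sigma_{XY})P_Y\|\le C\sqrt{\eta/\delta}
\]
with probability tending to one. Choose $\eta$ so that this bound is at most $c/4$, and then choose $m$ as above. With probability at least $1/2-o(1)$ we obtain $\hat\bu^T\Sigma_{XY}\hat\bv\ge c/2$. Both $\hat\bu^T\bx$ and $\hat\bv^T\by$ have variance at most one, so $R\ge c/2$ on this event. \hfill$\square$

\end{document}
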